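\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\ }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{When harmonic maps into pinched spheres are stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the harmonic map version of the Lawson--Simons conjecture: $\s^3$ and $\s^4$ carry strictly $1/4$-pinched metrics which receive non-constant stable harmonic maps from closed surfaces. On $\s^n$ we reach every pinching constant below $1/(n-1)$, hence every constant below $1/2$ on $\s^3$. In the opposite direction, a simply connected $\delta$-pinched $n$-manifold receives no such map when $\delta=7/10$ and $n\geq4$, or when $\delta=1/2$ and $n\geq51$.
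\end{abstract}

\section{Introduction}

Lawson and Simons proved that the round sphere contains no stable closed minimal submanifold, and conjectured the same for simply connected, strictly $1/4$-pinched manifolds \cite{LS}. Xin \cite{X} and Leung \cite{L} found the analogous theorem for the energy: if $n\geq3$, a stable harmonic map from the round $\s^n$ to any manifold, or from a closed manifold to the round $\s^n$, is constant. This led to the harmonic version of the conjecture (see \cite{H,Oh,Ok}), whose half concerning the target reads:

\begin{quote}
{\bf Conjecture:} {\it Every stable harmonic map from a closed connected manifold into a closed, simply connected, strictly $1/4$-pinched manifold of dimension $n\geq3$ is constant.}
\end{quote}

Howard \cite{H} proved this with $1/4$ replaced by constants $\delta(n)$ tending to $1$. Okayasu \cite{Ok} obtained $0.83$, which is the best dimension-free constant known to us. When the domain is a two-sphere and $n\geq4$, the conjecture follows from the work of Micallef and Moore \cite{MM}, even under pointwise pinching.

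Our results are related to an argument of Espinar and Rosenberg \cite{ER}. To prove that a family of immersed convex domains stays embedded when $\delta\leq K\leq1$, they play two lengths against each other. The first self-contact produces a geodesic loop, whose length is at least $2\pi$ by Klingenberg's estimate and at most $\pi/\sqrt\delta$ by Bonnet's. The two curvature bounds have very different roles here. The upper one controls the global size of the manifold, while the lower one is needed only along one geodesic. Our counterexamples have a parallel with this comparison, and our instability theorem uses its two ingredients:

\begin{itemize}
\item We build metrics for which both estimates are sharp at once: they have the shape of the unit sphere, but a prescribed network of geodesics sees a smaller curvature $\kappa$. For a loop, the two lengths balance at $\kappa=1/4$. For the energy of a well chosen network, the balance occurs at $\kappa=1/(n-1)$, and this defeats the conjecture.
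\item We apply Bonnet's index form argument to all the radii of the embedded ball of radius $\pi$ given by Klingenberg's estimate. This lowers Okayasu's constant.
\end{itemize}

Section \ref{S:lower} provides the metrics (Lemma \ref{L:flat}). A first application is that the original conjecture of Lawson and Simons cannot be extended to pointwise pinching:

\begin{quote}
{\bf Theorem \ref{T:geod}:} {\it For every odd $n\geq3$ and every $\delta<1$, some pointwise $\delta$-pinched metric on $\s^n$ has a strictly stable closed geodesic.}
\end{quote}

In Section \ref{S:nets} we pass from closed geodesics to networks, and from networks to surfaces. We obtain our main result:

\begin{quote}
{\bf Theorem \ref{T:main}:} {\it Let $n\geq3$, $\delta<1/(n-1)$ and $\delta'<1$. Arbitrarily $C^1$-close to the round metric on $\s^n$ there is a smooth metric $g$, both $\delta$-pinched and pointwise $\delta'$-pinched, such that some closed oriented Riemannian surface admits a non-constant stable harmonic map into $(\s^n,g)$.}
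\end{quote}

Thus the conjecture is false for $n=3$ and $n=4$, and on $\s^3$ it stays false if $1/4$ is replaced by any number below $1/2$. Among metrics $C^1$-close to the round one, the constant $1/(n-1)$ is optimal (Remark \ref{R:sharp}). Section \ref{S:unstable} treats arbitrary pinched metrics, and there we prove

\begin{quote}
{\bf Corollary \ref{C:values}:} {\it Every stable harmonic map from a closed connected manifold into a simply connected $\delta$-pinched $n$-manifold is constant in each of the following cases: $\delta=7/10$ and $n\geq4$; $\delta=3/5$ and $n\geq7$; $\delta=1/2$ and $n\geq51$.}
\end{quote}

We do not decide the conjecture in dimensions $n\geq5$, nor do we find the optimal constant among all metrics in any dimension. The globally pinched conjecture for minimal submanifolds is not affected by our examples.

Several ingredients have earlier sources. Lemma \ref{L:flat} is an instance of the local flexibility principle of Gromov and B\"ar--Hanke \cite{BH}. H.~Y.~Cheng \cite{C1,C2} constructed length-stable closed geodesics and geodesic nets in convex hypersurfaces by making the curvature small along them, without a pinching bound. Our passage to surfaces follows the method of Kohn and Sternberg \cite{KS}. In Section \ref{S:unstable} we use Ruh's connection \cite{R}, as Okayasu does, and test fields supported in a ball, as Howard does.

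\section{Lowering the curvature along geodesics}\label{S:lower}

We write $R(X,Y,Y,X)$ for the sectional curvature of an orthonormal pair $X,Y$.

\begin{definition}
A closed Riemannian manifold with sectional curvature $K>0$ is $\delta$-pinched if $\min K/\max K>\delta$. It is pointwise $\delta$-pinched if this inequality holds at every point, the extrema being taken over the tangent planes at that point.
\end{definition}

The next Lemma multiplies the whole curvature tensor by a constant along given geodesics, almost without changing distances.

\begin{lemma}\label{L:flat}
Let $(M,g_0)$ be closed, and let $\Gamma$ be a finite union of simple closed geodesics. Let $\chi:\Gamma\to[0,1]$ be smooth on each of them and zero near their intersection points. Given $0<\kappa<1$ and $\epsilon>0$, there are a smooth metric $g$ and a function $k:M\to[\kappa,1]$ such that:
\begin{enumerate}
\item[(a)] $\norm{g-g_0}_{C^1}<\epsilon$, and $g$, $g_0$ have the same $1$-jet along $\Gamma$;
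\item[(b)] $|K_g(\Pi)-k(x)K_{g_0}(\Pi)|<\epsilon$ for all $x\in M$ and all planes $\Pi\subset T_xM$;
\item[(c)] $R_g=\big(1-(1-\kappa)\chi\big)R_{g_0}$ at the points of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be one of the geodesics, and take Fermi coordinates $(t,x)$ along it, defined by a parallel normal frame. The flat metric $g_1=dt^2+|dx|^2$ does not depend on the frame, so it is defined on a whole tube around $\gamma$. The tensor $h=g_1-g_0$ satisfies
$$h=O(|x|^2),\qquad \partial h=O(|x|),\qquad \partial^2h=O(1).$$
Fix a smooth $\beta:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $L$ large, set
$$\psi(t,x)=(1-\kappa)\,\chi(t)\,\beta\Big(\frac{-\log|x|}{L}\Big),\qquad g=g_0+\psi h .$$
The function $\psi$ is smooth, equals $(1-\kappa)\chi(t)$ near $\gamma$, and is supported in $|x|\leq e^{-L}$. For $L$ large, the supports belonging to different geodesics are disjoint, and each meets $\Gamma$ only in its own geodesic. So we may make all these changes at once. Since $|x|\,|\partial\psi|+|x|^2|\partial^2\psi|=O(1/L)$, we get (a) and
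$$\partial^2g=(1-\psi)\,\partial^2g_0+\psi\,\partial^2g_1+O(1/L).$$

The components $R_{ijkl}$ of a metric are a constant-coefficient linear expression in its second derivatives, plus terms quadratic in its first derivatives. The first derivatives of $g_0$, $g_1$ and $g$ are $O(|x|)$, and $g_1$ is flat. Therefore
$$R_g=(1-\psi)R_{g_0}+O(1/L),$$
and the error vanishes on $\gamma$. This gives (b) and (c), with $k=1-\psi$.
\end{proof}

\begin{remark}
Take for $\Gamma$ a great circle of the unit sphere, and $\chi\equiv1$. The pinching of $g$ is as close to $\kappa$ as we wish, $\Gamma$ has length $2\pi$, and conjugate points along it are $\pi/\sqrt\kappa$ apart. Both lengths compared in \cite{ER} are thus realized on the same curve. However, $\Gamma$ is unstable for every $\kappa>0$, because it carries parallel normal fields. These fields can be removed by twisting the normal bundle, or by letting the curve branch.
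\end{remark}

\subsection{An application}

We first twist the normal bundle.

\begin{theorem}\label{T:geod}
For every odd $n\geq3$ and every $\delta<1$, some pointwise $\delta$-pinched metric on $\s^n$ has a strictly stable closed geodesic.
\end{theorem}

\begin{proof}
Let $g_0$ be the Berger metric obtained by multiplying the round metric by $t<1$ in the direction of the Hopf fibers. It is $\delta$-pinched if $t$ is close to $1$. A fiber $\Gamma$ is a geodesic of length $2\pi\sqrt t$, and the unit Killing field $\xi$ tangent to the fibers satisfies $\nabla_X\xi=\sqrt t\,iX$ for horizontal $X$. Horizontal fields invariant under the flow of $\xi$ close up along $\Gamma$ and satisfy $\nabla_\xi X=\sqrt t\,iX$. Hence the normal holonomy of $\Gamma$ is multiplication by $e^{-2\pi it}\neq1$. It follows that $\int|V'|^2\geq c\int|V|^2$ for all normal fields $V$ along $\Gamma$, with $c>0$.

Apply Lemma \ref{L:flat} with $\chi\equiv1$ and $\kappa\max K_{g_0}<c$. By (a) and (c), $\Gamma$ is a strictly stable geodesic of $g$. By (b), $g$ is pointwise $\delta$-pinched if $\epsilon$ is small enough.
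\end{proof}

The global pinching of these metrics is small, because $c$ is small. Branching is much more efficient.

\section{Harmonic nets}\label{S:nets}

Recall that a harmonic map $u:\Sigma\to M$ is {\it stable} if the second variation of $E(u)=\frac12\int|du|^2$,
\begin{equation}\label{E:second}
I(V)=\int_\Sigma\sum_\alpha\Big(|\nabla_{e_\alpha}V|^2-R\big(V,du(e_\alpha),du(e_\alpha),V\big)\Big),
\end{equation}
is non-negative for all fields $V$ along $u$. Here $\{e_\alpha\}$ is a local orthonormal frame of $\Sigma$.

\subsection{Basic properties}

Let $G$ be a finite connected graph whose edges $e$ are copies of $[0,1]$, with weights $w_e>0$. The energy of a continuous map $u:G\to M$ of class $H^1$ is
$$E(u)=\frac12\sum_ew_e\int_0^1|u_e'|^2 .$$

\begin{definition}
A harmonic net is a critical point of $E$ which is non-constant on every edge. If $d_e$ is the length of $u_e$, we call $\sigma_e=w_ed_e$ the tension of $e$.
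\end{definition}

Criticality means that the edges are geodesics and that $\sum\sigma_eT_e=0$ at each vertex, where the $T_e$ are the outgoing unit tangents. The images of different edges may cross or overlap. In terms of arc length, the second variation is
$$I(V)=\sum_e\sigma_e\int_0^{d_e}\big(|V'|^2-R(V,T,T,V)\big)\,ds,$$
defined on the $H^1$ fields along $u$ which are continuous on $G$. It differs from an equivalent squared $H^1$ norm by a compact form, so it is coercive whenever it is positive definite.

For a net in the unit sphere $\s^n\subset\R^{n+1}$ and $0<\kappa<1$, we consider instead
$$I_\kappa(V)=\sum_e\sigma_e\int_0^{d_e}\big(|V'|^2-\kappa|V^\perp|^2\big)\,ds ,$$
where $V^\perp$ is the part of $V$ normal to the edge. All our edges will be shorter than $\pi$. Let one of them join $p$ to $q$ and have length $d$. Write $V_p=a_0T+y_0$ and $V_q=a_1T+y_1$, where $T$ points from $p$ to $q$ and $y_0,y_1$ are orthogonal to $p$ and $q$. Set
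$$m=\sqrt\kappa,\qquad\Delta=(a_1-a_0)^2+|y_1-y_0|^2 .$$
As $md<\pi$, the integral over this edge is smallest, for given end values, when $a''=0$ and $y''+\kappa y=0$. Its value is then
$$\frac{(a_1-a_0)^2}{d}+\frac{m}{\sin md}|y_1-y_0|^2-m\tan\frac{md}2\,\big(|y_0|^2+|y_1|^2\big).$$
Consequently,
\begin{equation}\label{E:edge}
\int_0^d\big(|V'|^2-\kappa|V^\perp|^2\big)\,ds\ \geq\ \frac{\Delta}{d}-m\tan\frac{md}{2}\,\big(|y_0|^2+|y_1|^2\big).
\end{equation}
Also, $I_\kappa$ is positive on non-zero fields which vanish at all vertices. So $I_\kappa$ is positive definite as soon as the right-hand sides of \eqref{E:edge}, weighted by the tensions, add up to a positive definite form in the vertex values.

The following net is already enough to disprove the conjecture.

\begin{proposition}\label{P:cross}
Let $n\geq2$. Take as vertices the points $\pm e_1,\dots,\pm e_{n+1}$ of $\s^n$, and join each orthogonal pair by a quarter circle of tension $1$. This is a harmonic net, and $I_\kappa$ is positive definite if
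$$(n-1)\,m\tan\frac{m\pi}{4}<\frac2\pi .$$
For $n\leq4$, this holds for some $\kappa>1/4$.
\end{proposition}

\begin{proof}
The edges leave each vertex in opposite pairs, so the net is harmonic. Put $\norm V^2=\sum_p|V_p|^2$. At a vertex $p$, the sum of $a_0^2$ over the $2n$ edges is $2|V_p|^2$, and the sum of $|y_0|^2$ is $2(n-1)|V_p|^2$.

We show that $\sum_e\Delta\geq2\norm V^2$. The antipodal map preserves the net, so we may treat separately the even fields ($V_{-p}=V_p$) and the odd ones. On the edge $pq$ we have $a_0=\ip{V_p}q$ and $a_1=-\ip{V_q}p$. Add over the four edges joining $\pm e_i$ to $\pm e_j$. If $V$ is even, the products $a_0a_1$ cancel, and hence $\sum_e(a_1-a_0)^2=2\norm V^2$. If $V$ is odd, the products $\ip{y_0}{y_1}$ cancel, and hence $\sum_e|y_1-y_0|^2=2(n-1)\norm V^2$.

Now \eqref{E:edge}, with $d=\pi/2$, gives
$$I_\kappa(V)\geq\Big(\frac4\pi-2(n-1)\,m\tan\frac{m\pi}4\Big)\norm V^2 .$$
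For the last assertion, take $m=1/2$ and note that $\frac32(\sqrt2-1)<0.63<\frac2\pi$.
\end{proof}

Finer nets do better.

\begin{proposition}\label{P:fine}
If $n\geq3$ and $0<\kappa<1/(n-1)$, there is a harmonic net in $\s^n$ for which $I_\kappa$ is positive definite.
\end{proposition}

We postpone this computation to Section \ref{S:fine}. The last tool we need replaces a graph by a surface.

\begin{lemma}\label{L:thick}
Let $u_0:G\to M$ be a harmonic net in a closed Riemannian manifold, with positive definite second variation. Then there is a smooth non-constant stable harmonic map from a closed oriented Riemannian surface into $M$. The genus of the surface is the first Betti number of $G$.
\end{lemma}

\begin{proof}
Embed $M$ isometrically in a Euclidean space, and use the weights $w_e$ to define the $L^2$ and $H^1$ norms on $G$.

\begin{quote}
{\bf Claim 1:} {\it There is $\rho>0$ such that $E(u)>E(u_0)$ for every $u\in H^1(G,M)$ with $0<\norm{u-u_0}_{L^2}\leq\rho$.}
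\end{quote}

{\it Proof of Claim 1:} The energy is a smooth function on the Hilbert manifold $H^1(G,M)$, and its Hessian at $u_0$ is coercive. So $u_0$ is a strict local minimum for the $H^1$ topology. Suppose that $u_j\to u_0$ in $L^2$ and $E(u_j)\leq E(u_0)$. Then $u_j\to u_0$ weakly in $H^1$, and $E(u_j)\to E(u_0)$ by lower semicontinuity. Hence the convergence is strong, and $u_j=u_0$ for large $j$. This proves Claim 1.

\medskip

For each vertex $v$, let $S_v$ be a sphere with one hole for each edge at $v$. Give it a metric $\gamma_v$ which is a product near the boundary, the circle corresponding to $e$ having length $w_e$. For each edge, let $C_e=[0,1]\times\R/\mathbb Z$, with coordinates $(s,\theta)$. Glue these pieces as $G$ prescribes, to form an oriented surface $\Sigma$. For $0<\eta\leq1$, define
$$\gamma^\eta=ds^2+\eta^2w_e^2\,d\theta^2\ \text{ on }C_e,\qquad\gamma^\eta=\eta^2\gamma_v\ \text{ on }S_v .$$
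Each $\gamma^\eta$ is smooth in the charts given by its product collars. These metrics are bi-Lipschitz equivalent, so they define the same space $H^1(\Sigma,M)$. We measure norms with $\gamma^1$. The energy $E_\eta$ of $\gamma^\eta$ is given by
\begin{equation}\label{E:eta}
\frac{E_\eta(u)}{\eta}=\frac12\sum_ew_e\int_{C_e}\Big(|u_s|^2+\frac{|u_\theta|^2}{\eta^2w_e^2}\Big)ds\,d\theta+\frac1{2\eta}\sum_v\int_{S_v}|du|_{\gamma_v}^2 .
\end{equation}
We identify maps on $G$ with maps on $\Sigma$ which are independent of $\theta$ and constant on each $S_v$. For such maps \eqref{E:eta} equals $E(u)$, and the $L^2$ norm on $\Sigma$ dominates the one on $G$.

By the direct method, $E_\eta$ has a minimizer $u_\eta$ on
$$\mathcal B=\{u\in H^1(\Sigma,M):\ \norm{u-u_0}_{L^2}\leq\rho\}.$$

\begin{quote}
{\bf Claim 2:} {\it $u_\eta\to u_0$ in $L^2$ as $\eta\to0$.}
\end{quote}

{\it Proof of Claim 2:} We have $E_\eta(u_\eta)/\eta\leq E(u_0)$. By \eqref{E:eta}, the $u_\eta$ are bounded in $H^1$. Any sequence $\eta\to0$ therefore has a subsequence along which they converge, weakly in $H^1$ and strongly in $L^2$, to some $u\in\mathcal B$. Again by \eqref{E:eta}, $u_\theta=0$ on each $C_e$ and $du=0$ on each $S_v$. The traces of $u$ agree along the gluing circles, so $u\in H^1(G,M)$. Finally $E(u)\leq E(u_0)$ by lower semicontinuity, and Claim 1 gives $u=u_0$. This proves Claim 2.

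\medskip

Thus, for small $\eta$, the map $u_\eta$ is non-constant and $\norm{u_\eta-u_0}_{L^2}<\rho$. Since $M$ is bounded, any change of $u_\eta$ on a sufficiently small disk stays in $\mathcal B$. Hence $u_\eta$ minimizes energy on small disks, and it is a smooth harmonic map by Morrey's theorem \cite{M}. Any smooth variation of $u_\eta$ also stays in $\mathcal B$ for a short time, so $u_\eta$ is stable.
\end{proof}

\subsection{The counterexamples}

\begin{theorem}\label{T:main}
Let $n\geq3$, $\delta<1/(n-1)$ and $\delta'<1$. Arbitrarily $C^1$-close to the round metric on $\s^n$ there is a smooth metric $g$, both $\delta$-pinched and pointwise $\delta'$-pinched, such that some closed oriented Riemannian surface admits a non-constant stable harmonic map into $(\s^n,g)$.
\end{theorem}

\begin{proof}
Choose $\kappa>0$ with $\delta<\kappa<1/(n-1)$, and take the net $u_0$ of Proposition \ref{P:fine}. By coercivity and the Sobolev inequality on $G$, there is $c>0$ with
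$$I_\kappa(V)\geq c\,\sup|V|^2 .$$
Let $\Gamma$ be the union of the great circles which contain an edge. They have finitely many intersection points, so we can choose $\chi$ as in Lemma \ref{L:flat} with
$$\sum_e\sigma_e\int_0^{d_e}(1-\chi)\,ds<c .$$

Let $g$ be the metric given by that Lemma. By (b), its sectional curvatures at $x$ lie within $\epsilon$ of $k(x)\in[\kappa,1]$. So, for small $\epsilon$, $g$ is $\delta$-pinched and pointwise $\delta'$-pinched. By (a), $u_0$ is a harmonic net for $g$, and covariant derivatives along it are unchanged. By (c), its second variation is
$$I(V)=I_\kappa(V)-(1-\kappa)\sum_e\sigma_e\int_0^{d_e}(1-\chi)\,|V^\perp|^2\,ds ,$$
which is positive definite. Lemma \ref{L:thick} now provides the surface and the map.
\end{proof}

Using the net of Proposition \ref{P:cross} in this proof, we get the following statement, which is independent of Section \ref{S:fine}.

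\begin{corollary}
There are strictly $1/4$-pinched metrics on $\s^3$ and $\s^4$ which receive non-constant stable harmonic maps from closed surfaces of genus $17$ and $31$, respectively.
\end{corollary}

Domains of higher dimension are obtained by composing with a projection $\Sigma\times N\to\Sigma$, where $N$ is any closed manifold. The extra terms in \eqref{E:second} are non-negative.

\begin{remark}\label{R:sharp}
The constant in Theorem \ref{T:main} cannot be improved. Let $\delta>1/(n-1)$, and let $g$ be $\delta$-pinched and $C^1$-close to the round metric. Total scalar curvature is continuous for the $C^1$ topology, so $\max K\geq1-o(1)$ and $\min K\geq\delta-o(1)$. As in \cite{L}, let $V_i$ be the round gradients of the $n+1$ coordinate functions. For $g$-unit vectors $X$,
$$\sum_i|\nabla_XV_i|^2=1+o(1),\qquad\sum_iR(V_i,X,X,V_i)\geq(n-1)\delta-o(1).$$
Hence $\sum_iI(V_i\circ u)<0$ for every non-constant harmonic map $u$ into $(\s^n,g)$.
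\end{remark}

\section{Instability in simply connected manifolds}\label{S:unstable}

We now drop the assumption that the metric is close to the round one. Its place is taken by Klingenberg's estimate \cite{Kl}: a closed simply connected manifold with $1/4<K\leq1$ has injectivity radius at least $\pi$.

\begin{theorem}\label{T:unstable}
Let $n\geq3$ and $1/4<\delta<1$, and set
$$A=(n-1)\delta-\frac{1+\delta}2,\qquad C=(1-\delta)+\frac49(n-1)(1-\delta)^2 .$$
Assume that $A\geq n/4$ and $(4\delta-1)A\geq(4\delta+2)C$. Then every stable harmonic map from a closed connected manifold into a simply connected $\delta$-pinched manifold $M^n$ is constant.
\end{theorem}

\begin{proof}
Scale the metric so that $\delta<K\leq1$, and put
$$m=\sqrt\delta,\qquad c=\frac{1+\delta}2,\qquad\varepsilon=\frac{1-\delta}{2}.$$
Let $u:\Sigma\to M$ be a non-constant harmonic map, and let $p$ be the image of a point where $du\neq0$. The open ball $U$ of radius $\pi$ about $p$ is embedded. On $U\setminus\{p\}$, let $r$ be the distance to $p$, and write $\nu=\nabla r$, $H=\nabla^2r$ and $\tau=\tan(r/2)$.

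On the bundle $TM\oplus\R$, with $e=(0,1)$, consider the metric connection
$$D_X(V,\phi)=\big(\nabla_XV+\sqrt c\,\phi X,\ X\phi-\sqrt c\,\ip VX\big).$$
Its curvature annihilates $e$, and acts on $TM$ as
$$R^c(X,Y)V=R(X,Y)V-c\big(\ip YVX-\ip XVY\big).$$
The sectional curvatures of $R^c$ lie in $[-\varepsilon,\varepsilon]$. Hence $|R^c(\nu,Y)\nu|\leq\varepsilon|Y|$, and Berger's inequality, in the form given in \cite{Ka}, bounds $R^c$ by $4\varepsilon/3$ on any four unit vectors. Splitting off the direction $\nu$, we get for the Hilbert--Schmidt norm
\begin{equation}\label{E:HS}
\norm{R^c(\nu,Y)}\leq B|Y|,\qquad B^2=2\varepsilon^2+\frac{16}9(n-1)\varepsilon^2 .
\end{equation}
Observe that $C=B^2+2c\varepsilon$.

Let $s_0,\dots,s_n$ be an orthonormal frame of $TM\oplus\R$ over $U$ which is $D$-parallel along the radii. Define the skew endomorphisms $\omega(X)$ by $D_Xs_i=\omega(X)s_i$, so that $\omega(\nu)=0$. Let $\gamma:[0,r]\to U$ be a radius and $Y\perp\nu$ a vector at its end. If $J$ is the Jacobi field with $J(0)=0$ and $J(r)=Y$, then
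\begin{equation}\label{E:omega}
\omega(Y)=\int_0^r\mathcal P_s\,R^c\big(\gamma'(s),J(s)\big)\,\mathcal P_s^{-1}\,ds ,
\end{equation}
where $\mathcal P_s$ is $D$-parallel transport from $\gamma(s)$ to $\gamma(r)$. On normal vectors $\mathcal P_s$ is the usual parallel transport, while
$$\mathcal P_s^{-1}e=\Big(\sin\big(\sqrt c\,(r-s)\big)\gamma'(s),\ \cos\big(\sqrt c\,(r-s)\big)\Big).$$
It follows that $\omega(Y)e$ is a tangent vector orthogonal to $\nu$, and that
\begin{equation}\label{E:bounds}
\norm{\omega(Y)}\leq B\int_0^r|J|\,ds,\qquad|\omega(Y)e|\leq\sqrt c\,\varepsilon\int_0^r(r-s)\,|J|\,ds .
\end{equation}

Let $f=\cos(r/2)$, and let $s_i^T$ be the $TM$ component of $s_i$. Our test fields are
$$V_i=f\,s_i^T,\qquad Z=A\sin r\,\nu,$$
extended by zero outside $U$. The Rauch and Hessian comparison theorems give $\int|J|\leq\tau|Y|$ and $\cot r\leq H\leq m\cot mr$ on $\nu^\perp$. So these fields have bounded derivatives in $U$, and they are Lipschitz on $M$. Define on $U$ the quadratic form
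$$Q(X)=\sum_i\Big(|\nabla_XV_i|^2-R(V_i,X,X,V_i)\Big)+\ip{\nabla_XZ}X .$$
As $u$ is harmonic, $\int\sum_\alpha\ip{\nabla_{e_\alpha}(Z\circ u)}{du(e_\alpha)}=0$. The derivative of a Lipschitz field vanishes almost everywhere on its zero set. Therefore
$$\sum_iI(V_i\circ u)=\int_{u^{-1}(U)}\sum_\alpha Q\big(du(e_\alpha)\big).$$
By the choice of $p$, and since Lipschitz fields can be approximated in $H^1$ by smooth ones, it suffices to prove that $Q$ is negative definite on $U\setminus\{p\}$.

Write $X=\xi\nu+Y$ with $Y\perp\nu$. We have $\nabla_Xs_i^T=(\omega(Y)s_i)^T-\sqrt c\,\ip{s_i}eX$ and $\sum_i|s_i^T|^2=n$. Hence
$$\sum_i|\nabla_XV_i|^2=n\xi^2f'^2+f^2\Big(c|X|^2-2\sqrt c\,\ip{\omega(Y)e}Y+\norm{\omega(Y)}^2-|\omega(Y)e|^2\Big).$$
The curvature terms add up to $f^2\,{\rm Ric}(X,X)$, which exceeds $(n-1)\delta f^2|X|^2$ if $X\neq0$. Also, $\ip{\nabla_XZ}X=A\xi^2\cos r+2A\tau f^2H(Y,Y)$. For $X\neq0$ we obtain
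\begin{equation}\label{E:Q}
Q(X)<\Big(\frac n4-A\Big)\xi^2\sin^2\frac r2+f^2\,F(Y),
\end{equation}
where
$$F(Y)=\norm{\omega(Y)}^2+2\sqrt c\,|\omega(Y)e|\,|Y|+A\big(2\tau H(Y,Y)-|Y|^2\big).$$
The first term in \eqref{E:Q} is non-positive, so it remains to show that $F(Y)\leq0$ for $|Y|=1$.

Extend $Y$ along $\gamma$ by parallel transport, and consider Bonnet's comparison field $W(s)=\frac{\sin ms}{\sin mr}\,Y$. Set
$$w=\int_0^r|W|\,ds=\frac1m\tan\frac{mr}2,\qquad v=\int_0^r|J-W|\,ds,\qquad\lambda=\frac{4\delta-1}3 .$$
By convexity of the tangent, $r/2\leq w\leq\tau$.

\begin{quote}
{\bf Claim 1:} {\it $\norm{\omega(Y)}^2+2\sqrt c\,|\omega(Y)e|\leq C(w+v)^2$.}
\end{quote}

{\it Proof of Claim 1:} Clearly $\int|J|\leq w+v$. Since $mr<\pi$, we have $|W(s)|\geq|W(r-s)|$ for $s\geq r/2$. Thus
$$\int_0^r(r-s)\,|J|\,ds\leq\frac r2\,w+rv\leq(w+v)^2 .$$
Claim 1 follows from \eqref{E:bounds} and $C=B^2+2c\varepsilon$.

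\begin{quote}
{\bf Claim 2:} {\it $2\tau H(Y,Y)\leq1-\lambda w^2-v^2$.}
\end{quote}

{\it Proof of Claim 2:} Let $\mathcal I$ be the index form of $\gamma$. Then $\mathcal I(J,J)=H(Y,Y)$, and the lower curvature bound gives $\mathcal I(W,W)\leq m\cot mr$. Put $y=|W-J|$, which vanishes at both ends. As $J$ is a Jacobi field and $K\leq1$,
$$m\cot mr-H(Y,Y)\geq\mathcal I(W-J,W-J)\geq\int_0^r(y'^2-y^2)\,ds .$$
The last form is positive definite on $H^1_0(0,r)$, because $r<\pi$. The function $\zeta(s)=\cos(s-\frac r2)/\cos\frac r2-1$ belongs to this space and solves $-\zeta''-\zeta=1$. By the Cauchy--Schwarz inequality for this form,
$$v^2\leq\int_0^r\zeta\,ds\int_0^r(y'^2-y^2)\,ds,\qquad\int_0^r\zeta\,ds=2\tau-r\leq2\tau .$$
Since $2m\cot mr=(1-\delta w^2)/w$, we arrive at
$$2\tau H(Y,Y)\leq\frac\tau w\,(1-\delta w^2)-v^2 .$$

We must check that $\frac\tau w(1-\delta w^2)\leq1-\lambda w^2$. Let $z=\delta w^2$. If $z\geq1$, this follows from $\tau\geq w$ and $\lambda\leq\delta$. If $z<1$, we must show that $\tau\leq\Phi(w)$, where
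$$\Phi(w)=w+\frac{bw^3}{1-z},\qquad b=\delta-\lambda=\frac{1-\delta}3 .$$
As a function of $w$, $\tau$ solves $(1+z)\tau'=1+\tau^2$ with $\tau(0)=0$. On the other hand,
$$(1+z)\Phi'-1-\Phi^2=\frac{bw^2}{(1-z)^2}\Big(8z-4z^2-2w^2(1-z)-bw^4\Big).$$
This is non-negative, because $\delta>1/4$ gives $w^2\leq4z$ and $b\leq1/4$. So $\Phi$ is a supersolution with $\Phi(0)=0$, and $\tau\leq\Phi$. This proves Claim 2.

\medskip

The two Claims and the Cauchy--Schwarz inequality yield
$$F(Y)\leq C(w+v)^2-A(\lambda w^2+v^2)\leq\Big(C\big(1+\tfrac1\lambda\big)-A\Big)(\lambda w^2+v^2).$$
Since $1+1/\lambda=(4\delta+2)/(4\delta-1)$, the right-hand side is non-positive by hypothesis.
\end{proof}

For fixed $\delta$, both hypotheses are linear inequalities in $n$, and substitution gives:

\begin{corollary}\label{C:values}
Every stable harmonic map from a closed connected manifold into a simply connected $\delta$-pinched $n$-manifold is constant in each of the following cases: $\delta=7/10$ and $n\geq4$; $\delta=3/5$ and $n\geq7$; $\delta=1/2$ and $n\geq51$.
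\end{corollary}

\section{Proof of Proposition \ref{P:fine}}\label{S:fine}

We choose the vertices and the tensions so that every sum we need is the exact integral of a polynomial.

Let $\mu$ be the invariant probability measure on $\s^n$, and fix an integer $N\geq2$. There are a finite set $P\subset\s^n$ and weights $c_p>0$ such that
$$\sum_{p\in P}c_p\,\phi(p)=\int\phi\,d\mu$$
for all polynomials $\phi$ of degree at most $2N+2$. Indeed, the right-hand side defines a functional in the convex hull of the point evaluations, and Carath\'eodory's theorem applies. After symmetrizing, we may assume that $P=-P$ and $c_{-p}=c_p$.

For $p,q\in\s^n$ at distance $d$, put $t=\cos^2(d/2)=(1+\ip pq)/2$. Join each pair $p,q\in P$ with $q\neq\pm p$ by the shortest arc, with tension
$$\sigma_{pq}=c_pc_q\,t^N\sin d .$$
The graph is connected, since $P$ spans $\R^{n+1}$. The sum of the outgoing unit tangents at $p$, weighted by the tensions, is
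$$c_p\sum_qc_q\,t^N\big(q-\ip pqp\big)=c_p\int t^N\big(q-\ip pqp\big)\,d\mu(q)=0 .$$
So we have a harmonic net.

First, we estimate one edge. In the notation of \eqref{E:edge}, $\ip{V_p}{V_q}=a_0a_1\cos d+\ip{y_0}{y_1}$, and hence
$$\Delta=|V_p-V_q|^2-4(1-t)\,a_0a_1\geq|V_p-V_q|^2-2(1-t)(a_0^2+a_1^2).$$
Moreover,
$$\frac{\sin d}d\geq t,\qquad m\sin d\,\tan\frac{md}2\leq\kappa\sin d\,\tan\frac d2=2\kappa(1-t).$$
Using these inequalities and $t\leq1$ in \eqref{E:edge}, we see that the edge $pq$ contributes to $I_\kappa(V)$ at least
\begin{equation}\label{E:two}
c_pc_q\Big(t^{N+1}|V_p-V_q|^2-2t^N(1-t)\big(a_0^2+\kappa|y_0|^2+a_1^2+\kappa|y_1|^2\big)\Big).
\end{equation}

Second, we add up the negative terms. Write $\norm V^2=\sum_pc_p|V_p|^2$ and $M_j=\int t^j\,d\mu(q)$. The variable $t$ has density proportional to $(t(1-t))^{n/2-1}$, so
$$M_N-M_{N+1}=\frac n{2N+n}\,M_{N+1}.$$
We have $t^N(1-t)a_0^2=\frac14t^{N-1}\ip{V_p}q^2$ and $|y_0|^2=|V_p|^2-a_0^2$. Thus $t^N(1-t)(a_0^2+\kappa|y_0|^2)$ is a polynomial in $q$ of degree at most $N+1$, which vanishes at $q=\pm p$. The mean of $a_0^2$ over the directions at $p$ is $|V_p|^2/n$. Therefore the negative terms of \eqref{E:two} add up to
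\begin{equation}\label{E:neg}
-\,\frac{2\big(1+(n-1)\kappa\big)}{2N+n}\,M_{N+1}\norm V^2 .
\end{equation}

Third, the positive terms add up to
$$\mathcal D(V)=\frac12\sum_{p,q}c_pc_q\,t^{N+1}|V_p-V_q|^2=M_{N+1}\big(\norm V^2-\ip{\mathcal KV}V\big),$$
where $\mathcal K$ is the operator on $L^2(P,c)$ with kernel $t^{N+1}/M_{N+1}$, acting on each component of $V$. By the Funk--Hecke formula, this kernel equals $\sum_{j=0}^{N+1}\mu_jZ_j(p,q)$. Here $Z_j$ is the reproducing kernel of the spherical harmonics of degree $j$, and
$$\mu_0=1,\qquad\frac{\mu_{j+1}}{\mu_j}=\frac{N+1-j}{N+1+n+j}.$$
Restriction to $P$ preserves the inner products of harmonics of degree at most $N+1$. So $\mathcal K$ acts as $\mu_j$ on those of degree $j$, and as zero on their orthogonal complement. The $\mu_j$ decrease, and
$$1-\mu_1=\frac n{N+n+1}\ \geq\ \frac{1-\mu_2}{n+1}=\frac{2N+n+2}{(N+n+1)(N+n+2)}=:\theta_N .$$

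The even and odd parts of $V$ are tangent fields, orthogonal for both $\mathcal D$ and the norm. If $V$ is odd, it is orthogonal to the constants, and $\mathcal D(V)\geq M_{N+1}(1-\mu_1)\norm V^2$. If $V$ is even, it is orthogonal to the harmonics of degree one. Its mean $\bar V=\sum_pc_pV_p$ satisfies
$$|\bar V|^2=\sum_pc_p\ip{V_p}{\bar V-\ip{\bar V}pp}\leq\sqrt{\frac n{n+1}}\;\norm V\,|\bar V| ,$$
because $V_p\perp p$. Hence
$$\mathcal D(V)\geq M_{N+1}(1-\mu_2)\big(\norm V^2-|\bar V|^2\big)\geq M_{N+1}\frac{1-\mu_2}{n+1}\,\norm V^2 .$$
In both cases, and therefore for all $V$, we get $\mathcal D(V)\geq M_{N+1}\theta_N\norm V^2$.

Together with \eqref{E:neg}, this gives
$$I_\kappa(V)\geq M_{N+1}\Big(\theta_N-\frac{2\big(1+(n-1)\kappa\big)}{2N+n}\Big)\norm V^2 .$$
As $N\to\infty$, $N$ times the bracket tends to $1-(n-1)\kappa>0$. So $I_\kappa$ is positive definite for large $N$, and Proposition \ref{P:fine} is proved.\hfill$\Box$

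\end{document}
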